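\documentclass[3p,preprint]{elsarticle}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}
\newproof{proof}{Proof}

\newcommand{\NCM}{\mathsf{NCM}}
\newcommand{\NPDA}{\mathsf{NPDA}}
\newcommand{\NFA}{\mathsf{NFA}}
\newcommand{\Nge}{\mathsf{Nge}}
\newcommand{\MAX}{{\rm MAX}}
\newcommand{\MIN}{{\rm MIN}}
\newcommand{\Trio}{{\cal C}}
\newcommand{\ex}{{\rm ex}}
\newcommand{\id}{{\rm id}}
\newcommand{\St}{{\rm St}}

\begin{document}

\begin{frontmatter}

\title{On Store Languages and the Non-Generators of the Context-Free Languages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A context-free language is a generator if every context-free language is its image under some finite transducer. The non-generators form the largest full AFL properly contained in the context-free languages, and a conjecture going back to Greibach's work of 1970 states that this family is not principal. The conjecture is proven here in a stronger form: from any recursively enumerable list of grammars for non-generators, a non-generator can be constructed that is missing from the list. Hence, the non-generators cannot be obtained from finitely many languages by transductions, substitutions, or any other finite set of effective operations. The proof examines the contents of a pushdown at a fixed point of the input, and converts questions about these contents into questions about machines with only reversal-bounded counters. In particular, it is decidable whether a context-free language has a word whose first block is longest, and also whether it has a word whose first block is shortest, although it is undecidable whether it has a word with both properties.
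\end{abstract}

\begin{keyword}
Context-Free Languages \sep Store Languages \sep Counter Machines \sep Full Trios \sep Generators \sep Decidability
\end{keyword}

\end{frontmatter}

\section{Introduction}
\label{sec:intro}

A classical way of comparing two languages is to ask whether a finite transducer can turn one into the other. The images of a language $L$ under finite transducers form the full trio (or rational cone) generated by $L$, and a family of this form is called principal. For example, the Chomsky--Sch\"utzenberger theorem implies that the context-free languages are principal, generated by the Dyck language on two pairs of brackets. The linear languages and the one-counter languages are principal as well \cite{Berstel}. A context-free language that generates all of the context-free languages is called a generator, and the remaining context-free languages form the family $\Nge$ of non-generators.

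It follows from work of Greibach \cite{GreibachChains} that $\Nge$ is a full AFL closed under substitution. It contains every full trio that is properly contained in the context-free languages. The question of whether $\Nge$ is principal, that is, whether there is a hardest non-generator, goes back to that work. The conjecture that it is not is one of the main open problems on families of context-free languages \cite{ABBN,Berstel,BerstelBoasson}. Boasson \cite{Boasson1973} proved that $\Nge$ is strictly larger than the substitution closure of the linear and the one-counter languages, and later studied its relationship to substitution further \cite{Boasson1985}. Beauquier \cite{Beauquier} characterized the generators by their systems of iterating pairs. However, the usual method for showing that a substitution-closed family is not principal is to present it as the closure of a smaller family that is not closed under substitution, and no such presentation is available for $\Nge$. To our knowledge, the conjecture has remained open.

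Separately from this, there has been a study of store languages. The store language of a machine consists of the state and store contents that occur in its accepting computations. For a pushdown automaton, it is regular \cite{GreibachStore}. Ibarra and McQuillan \cite{IM} proved that when reversal-bounded counters are added, the store language can still be accepted without a pushdown. Their proof separates the symbols that remain on the pushdown from the excursions made in between, and uses Parikh's theorem to replace each excursion with a finite automaton. Questions about the original machine then become decidable questions about counter machines. Here, this method is used to prove the conjecture.

The grammars of a principal family can be listed by an algorithm, by running through all transducers. It is therefore enough to show that no algorithm lists grammars for exactly the non-generators. This connection between complete languages and enumerations is familiar from complexity theory \cite{HH}. Notice that it does not suffice to know that being a generator is undecidable, since a list needs only one grammar for each language, and it could always choose a convenient one. What is needed are non-generators for which {\em every} grammar gives away the answer to an undecidable question.

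In Section \ref{sec:criterion}, a finite witness for being a generator is given. In Section \ref{sec:blocks}, the method of \cite{IM} is applied to two languages, $\MAX$ and $\MIN$. Disjointness from a context-free language is decidable for each of them, but not for their intersection. Next, in Section \ref{sec:family}, a language $L_Z$ is associated with every two-counter machine $Z$, and it is shown to be a non-generator if $Z$ does not halt. In Section \ref{sec:tests}, a sequence of tests is described (summarized in Table \ref{tests}) that every grammar for $L_Z$ passes, and that no grammar for a non-generator passes if $Z$ halts. The conjecture and its extensions follow in Section \ref{sec:main}.

\section{Preliminaries}
\label{sec:prelims}

The reader is assumed to be familiar with context-free grammars, their normal forms and closure properties, and pushdown automata ($\NPDA$s) \cite{HU}. The empty word is $\lambda$, and $|w|_a$ counts the occurrences of $a$ in $w$. For a nonterminal $A$, $L(A)$ is the set of terminal words derived from $A$, and $L(A_1\cdots A_m) = L(A_1)\cdots L(A_m)$. A grammar is {\em reduced} if every nonterminal occurs in the derivation of some terminal word from the start symbol. A nonterminal $A$ is {\em expansive} if $A \Rightarrow^* xAyAz$ for some terminal words $x,y,z$. Context-free languages are always given to algorithms by grammars.

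For a language $L$, let $\Trio(L)$ be the family of images of $L$ under finite transducers. This is the smallest family containing $L$ that is closed under homomorphism, inverse homomorphism, and intersection with regular languages, i.e.\ the smallest {\em full trio} containing $L$ \cite{Berstel}. A {\em full AFL} is a full trio closed under union, concatenation, and Kleene star. A full trio (full AFL) is {\em principal} if it is the smallest one containing some single language. A context-free language $L$ is a {\em generator} if $\Trio(L)$ is the family of all context-free languages, and $\Nge$ is the family of context-free languages that are not generators. The one-counter languages form a full AFL properly contained in the context-free languages \cite{Berstel}, and so they are in $\Nge$.

An $\NCM$ is a one-way nondeterministic finite automaton with finitely many counters, each of which switches between increasing and decreasing a bounded number of times. A {\em parenthesis grammar} is a context-free grammar in which every production has the form $A \to [\alpha]$, where the two terminals $[$ and $]$ do not occur in $\alpha$. The following known results are used.

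\begin{proposition}
\label{known}
The following hold.
\begin{enumerate}
\item \cite{Parikh} Given a context-free language, a regular language with the same Parikh image can be constructed.
\item \cite{GreibachStore,IM} The store language of an $\NPDA$ is effectively regular.
\item \cite{Ibarra1978} Emptiness is decidable for $\NCM$.
\item \cite{Knuth,McNaughton} It is decidable whether an arbitrary context-free grammar and a parenthesis grammar generate the same language.
\item \cite[Chapter VII]{Berstel} The language $E$ generated by $S \to aSbSc \mid d$ is a generator.
\item \cite{GreibachChains,Berstel} $\Nge$ is a full AFL closed under substitution.
\end{enumerate}
\end{proposition}

Let $F$ be the free group on $\{p,q\}$, with identity $\id$. Three standard facts are needed \cite{LS}: two elements of $F$ that do not commute freely generate a free subgroup; the centralizer of any element other than $\id$ is cyclic; and for any finite subset of $F - \{\id\}$, there is a homomorphism to a finite group whose kernel avoids that subset.

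Let $\Delta = \{a,b,c,d\}$, and define a homomorphism $\varphi$ from $\Delta^*$ to $F$ by
$$\varphi(a) = p, \qquad \varphi(b) = p^{-1}q, \qquad \varphi(c) = q^{-1}, \qquad \varphi(d) = \id.$$
Let $D = \varphi^{-1}(\id)$. By induction, $E \subseteq D$. The {\em excess} of $w \in \Delta^*$ is $\ex(w) = |w|_a - |w|_c$. This is the sum of the exponents in $\varphi(w)$, and so it is zero on $D$.

If $\varphi$ is constant on the language of a reduced grammar, then by cancellation it is constant on each $L(A)$, and this value is written $\varphi(A)$ (compare \cite{MS}). Thus, it is decidable whether $\varphi$ is constant on a context-free language: assign to each nonterminal the value of one of its words, and check that every production preserves the values.

\begin{example}
\label{trees}
Let $t_0 = d$ and $t_{h+1} = a\,t_h\,b\,t_h\,c$. Then $t_h \in E$ describes the complete binary tree of height $h$, and $|t_h| = 2^{h+2}-3$. For a position $i$, $0 \leq i \leq |t_h|$, let its {\em value} $v(i)$ be the image under $\varphi$ of the prefix of length $i$. For $t_1 = adbdc$, the values are $\id,p,p,q,q,\id$. In general, it follows by induction on $h$ that the values are the words over $\{p,q\}$ of length at most $h$, that each is taken at exactly two positions, and that the positions whose values begin with a given word form an interval.
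\end{example}

\section{A Criterion for Generators}
\label{sec:criterion}

In this section, it is shown that a single derivation can witness that a subset of $D$ is a generator. The criterion is in the spirit of Beauquier's characterization \cite{Beauquier}, but a direct proof is given of the form required here. Let
$$R = a^*dc^*(ba^*dc^*)^*.$$
In a word of $R$, each $a$ or $b$ is followed by $a$ or $d$, and each $c$ or $d$ is either last or is followed by $b$ or $c$.

\begin{lemma}
\label{ER}
$E = R \cap D$.
\end{lemma}
\begin{proof}
Clearly $E \subseteq R \cap D$. Let $w \in R \cap D$. If $w$ has a factor $adbdc$, then replacing it with $d$ gives a shorter word of $R \cap D$. That word is in $E$ by induction, and therefore so is $w$.

Otherwise, the occurrences of $adb$ and $bdc$ in $w$ are pairwise disjoint. Write out $\varphi(w)$ using $q$ for each $adb$, $p^{-1}$ for each $bdc$, and the image under $\varphi$ for each remaining letter. A factor $pp^{-1}$ would require a remaining $a$ to be followed by $db$, and a factor $qq^{-1}$ would require a remaining $c$ to be preceded by $bd$, both of which are impossible. Also, a piece whose image ends with an inverse ends with the letter $c$, so the next piece starts with $b$ or $c$, and its image starts with an inverse. Hence, there is no factor $p^{-1}p$ or $q^{-1}q$ either. The word written is freely reduced, so it is empty, and $w = d$.
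\qed \end{proof}

Let $G$ be a reduced grammar with $L(G) \subseteq D$. A nonterminal $A$ is {\em rich} if there is a derivation $A \Rightarrow^* xAyAz$, with $x,y,z \in \Delta^*$, such that $\varphi(x)$ and $\varphi(x)\varphi(A)\varphi(y)$ do not commute. If $G$ has a rich nonterminal, then this can be discovered by enumerating derivations.

\begin{lemma}
\label{richgenerates}
If $G$ has a rich nonterminal and $L(G) \subseteq K \subseteq D$, then $E \in \Trio(K)$.
\end{lemma}
\begin{proof}
Let $A,x,y,z$ be as above, let $g = \varphi(A)$, and let $t \in L(A)$. Choose terminal words $\alpha,\beta$ such that the start symbol derives $\alpha A \beta$. Let $\mu$ be the homomorphism that maps $a,b,c,d$ to $x,y,z,t$ respectively. Then $\alpha\mu(w)\beta \in L(G)$ for all $w \in E$.

The endomorphism $\theta$ of $F$ with $\theta(p) = \varphi(x)$ and $\theta(q) = \varphi(x)g\varphi(y)$ is injective, since these two elements do not commute. Also,
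$$\varphi(y) = g^{-1}\theta(p^{-1}q), \qquad \varphi(z) = g^{-1}\theta(q^{-1})g, \qquad \varphi(t) = g.$$
It follows that $\varphi(\mu(w)) = \theta(\varphi(w))g$ for all $w \in R$. Since $\varphi(\alpha)g\varphi(\beta) = \id$, a word $w \in R$ with $\alpha\mu(w)\beta \in D$ has $\varphi(w) = \id$, and is in $E$ by Lemma \ref{ER}. Hence, $E = \{w \in R \mid \alpha\mu(w)\beta \in K\} \in \Trio(K)$.
\qed \end{proof}

\begin{lemma}
\label{richexists}
If $G$ is reduced, $L(G) \subseteq D$, and $t_h \in L(G)$ for infinitely many $h$, then $G$ has a rich nonterminal.
\end{lemma}
\begin{proof}
Suppose that no nonterminal is rich. First, consider an expansive nonterminal $A$, with $A \Rightarrow^* xAyAz$, and let
$$H_A = \{\varphi(x') \mid A \Rightarrow^* x'Az', \ x',z' \in \Delta^*\}.$$
Put $r = \varphi(x)$ and $s = \varphi(x)\varphi(A)\varphi(y)$. By continuing the derivation from both copies of $A$, the elements $rf$ and $sf'$ commute for all $f,f' \in H_A$. If $H_A \neq \{\id\}$, then some $sf'$ is different from $\id$. Its centralizer contains $r$ and every $rf$, and so it contains $H_A$. In either case, $H_A$ is contained in a cyclic group.

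Now take a derivation tree for $t_h$, $h \geq 1$. All implied constants below depend only on $G$. Each node derives the factor between two positions, its start and its end. Divide the inner nodes into {\em regions}, which are the maximal connected sets of nodes whose labels can all be reached from one another in $G$. It will be shown that the nodes of one region have only $O(h)$ different starts. Let $A$ be the label of the top node of the region, and let $i_0$ be its start.

Assume $A$ is expansive. For each label $B$ in the region, fix a derivation $B \Rightarrow^* x_BAz_B$. If a node of the region has label $B$ and start $i$, then $v(i_0)^{-1}v(i)\varphi(x_B)$ is an element of $H_A$ of length $O(h)$. A cyclic subgroup of $F$ has only $O(h)$ such elements. So there are $O(h)$ possibilities for $v(i)$, and for $i$ by Example \ref{trees}.

Assume $A$ is not expansive. Then the region is a path, and there is a position $m$ with $i \leq m \leq j$ for the start $i$ and the end $j$ of each of its nodes. By Example \ref{trees}, the longest common prefix of $v(i)$ and $v(j)$ is a prefix of $v(m)$. Moreover, $v(i)^{-1}v(j) = \varphi(B)$, where $B$ is the label of the node, and this has bounded length. So $v(i)$ is one of at most $h+1$ prefixes of $v(m)$ followed by a word of bounded length. Again, there are $O(h)$ possibilities for $i$.

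The value at the start of a child is obtained from the value at the start of its parent by multiplying by one of finitely many elements. So the children of the nodes of a region also have $O(h)$ different starts. Those children that are outside the region and derive non-empty words have pairwise different starts, and hence there are $O(h)$ of them. If $G$ has $k$ nonterminals, then a path from the root meets at most $k$ regions. Therefore, $|t_h| = O(h^k)$, which is false for large $h$.
\qed \end{proof}

\section{Store Languages and Comparisons of Blocks}
\label{sec:blocks}

The {\em blocks} of a word $0^{n_0}10^{n_1}1\cdots 0^{n_k}1$ are its factors $0^{n_0},\ldots,0^{n_k}$. Define
\begin{eqnarray*}
\MAX & = & \{0^{n_0}10^{n_1}1\cdots 0^{n_k}1 \mid k \geq 0, \ n_i \leq n_0 \mbox{~for all~} i\},\\
\MIN & = & \{0^{n_0}10^{n_1}1\cdots 0^{n_k}1 \mid k \geq 0, \ n_i \geq n_0 \mbox{~for all~} i\}.
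\end{eqnarray*}
Their complements are one-counter languages, since a machine can store $n_0$ and guess a block that is too long or too short. The words in both languages are those in which all blocks have the same length, and such blocks can be used to simulate a two-counter machine. All two-counter machines below start with both counters at zero.

\begin{lemma}
\label{undecidable}
Given a two-counter machine $Z$, a $\lambda$-free grammar without expansive nonterminals can be constructed for a language $C_Z$ such that $C_Z \cap \MAX \cap \MIN \neq \emptyset$ if and only if $Z$ halts.
\end{lemma}
\begin{proof}
Encode counter values $i,j$ by $x = 2^i3^j$, as in \cite{Minsky}. Each transition $t$ then acts as a partial function $f_t$ on the positive integers. For some $m \in \{2,3\}$, it multiplies by $m$, or divides multiples of $m$ by $m$, or is the identity on the non-multiples of $m$. The languages $J_t = \{0^x10^{f_t(x)} \mid f_t(x) \mbox{~is defined}\}$ and $I = \{0^y10^y \mid y \geq 0\}$ are linear. Let $C_Z$ be the union of
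$$0 \, I J_{t_1} \, I J_{t_2} \cdots I J_{t_k} \, 0^*1$$
over all paths $t_1\cdots t_k$ from the initial state to the halting state in the state diagram of $Z$. A right-linear grammar that calls linear grammars generates $C_Z$, and it has no expansive nonterminals.

The block lengths in a word of $C_Z$ have the form
$$1+y_1, \quad y_1+x_1, \quad f_{t_1}(x_1)+y_2, \quad y_2+x_2, \quad \ldots, \quad y_k+x_k, \quad f_{t_k}(x_k)+y_{k+1}.$$
If they are all equal, then $x_1 = 1$ and $x_{i+1} = f_{t_i}(x_i)$, giving a halting computation. Conversely, given a halting computation, the $y_i$ can be chosen to make all of the lengths equal to any sufficiently large number.
\qed \end{proof}

In contrast, each of $\MAX$ and $\MIN$ alone leads to a decidable problem. Intuitively, after a pushdown automaton has read the first block, all that matters is the length of the block and the contents of the pushdown. As in the proof of \cite[Lemma 2]{IM}, the excursions between the symbols that remain on the pushdown only contribute to a count, and so they can be replaced with finite automata. This is expressed with grammars in the next lemma.

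\begin{lemma}
\label{storeform}
Given a context-free language $C \subseteq (0^*1)^+$, an alphabet $\Gamma$, a regular language $W \subseteq \Gamma^+$, and context-free languages $L_X$ for $X \in \Gamma$ can be constructed such that
$$C = \bigcup_{X_0X_1\cdots X_n \in W} 0^n1\,L_{X_0}L_{X_1}\cdots L_{X_n}.$$
\end{lemma}
\begin{proof}
Take a grammar for $C$ in Chomsky normal form, with nonterminals $V$. In a derivation tree, follow the path from the first $1$ up to the root. The siblings to the left of this path derive the first block, and those to the right, in the order they are met, derive everything after the first $1$.

Build an $\NFA$ over $\{0\} \cup V$ that follows such a path. Its states include $V$, the initial states are those $A$ with $A \to 1$, and the final state is the start symbol. For each production $A' \to AB$, it can go from $A$ to $A'$ reading the letter $B$. For each production $A' \to BA$, it can go from $A$ to $A'$, through new states, reading any word of $L(B) \cap 0^*$. This language is effectively regular by Proposition \ref{known}(1). Then $C$ is the union of the languages $0^n1L(\gamma)$, where $n$ is the number of $0$'s in an accepted word, and $\gamma$ is what remains of it when they are erased.

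Let $\Gamma$ be the set of pairs of states. For $X = (s,s')$, let $L_X$ be the union of the $L(\gamma)$ over all $\gamma \in V^*$ that lead from $s$ to $s'$, which is context-free. Let $W$ consist of all $(s_0,s_0')\cdots(s_n,s_n')$ such that $s_0$ is initial, $s_n'$ is final, and there is a transition on $0$ from $s_i'$ to $s_{i+1}$ for each $i < n$. Cutting each accepting path at its transitions on $0$ gives the result.
\qed \end{proof}

\begin{proposition}
\label{decidable}
Given a context-free language $C$, it is decidable whether $C \cap \MAX = \emptyset$, and it is decidable whether $C \cap \MIN = \emptyset$.
\end{proposition}
\begin{proof}
A word in the intersection can be searched for, so it suffices to give a procedure that halts exactly when the intersection is empty. Intersect $C$ with $(0^*1)^+$ and apply Lemma \ref{storeform}. By splitting each letter of $\Gamma$ into three, it can be assumed that the words of each $L_X$ all have no $1$, all have exactly one $1$, or all have at least two.

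The {\em sketch} of a word of $L_X$ is obtained by keeping just one of the blocks that lie between two $1$'s, namely a longest one when considering $\MAX$, and a shortest one when considering $\MIN$. Depending on $X$, a sketch has the form $0^i$, $0^i10^j$, or $0^i10^m10^j$, and it is identified with its vector of exponents. Let $B_X$ be the set of sketches of words of $L_X$. A {\em candidate} is a sequence
$$(X_0,\beta_0)\cdots(X_n,\beta_n), \qquad X_0\cdots X_n \in W, \quad \beta_i \in B_{X_i}.$$
It is a {\em solution} if every block of $\beta_0\cdots\beta_n$ has length at most $n$ (for $\MAX$), or at least $n$ (for $\MIN$). The intersection is non-empty if and only if there is a solution.

For $N \geq 1$, let $B_X^N$ be obtained from $B_X$ by changing every entry that is at least $N$ to $N$ (for $\MAX$), or to $\infty$ (for $\MIN$). This finite set can be computed, since the words that give any one such vector form a regular language. Define $N$-candidates and $N$-solutions using $B_X^N$ in place of $B_X$. The $N$-candidates form a regular language over a finite alphabet. Clearly, if there is a solution, then there is an $N$-solution for every $N$. It will be shown that the existence of an $N$-solution is decidable, and that for large enough $N$ it implies the existence of a solution. The procedure then searches for an $N$ with no $N$-solution.

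First, consider $\MAX$. Take a finite automaton for the $N$-candidates with no useless states. If some cycle reads a letter whose sketch contains a $1$, then repeating the cycle increases $n$ while the blocks stay bounded, and there is an $N$-solution. Otherwise, there is a computable bound on the number of blocks. An $\NCM$ with two counters for each block can then accept the $N$-solutions, and Proposition \ref{known}(3) applies.

By Dickson's lemma, each $B_X$ has finitely many minimal vectors under the componentwise order. If $N$ is at least all of their entries, then every vector of $B_X^N$ is greater than or equal to a vector of $B_X$. Using these smaller vectors turns an $N$-solution into a solution.

Next, consider $\MIN$. The finite blocks of an $N$-candidate have total length at most $3N(n+1)$. So an $N$-solution with $n \geq 1$ has at most $6N$ finite blocks, and one with $n = 0$ has at most two blocks. An $\NCM$ can accept the $N$-solutions by guessing at most $6N$ blocks to compare with $n$, and checking in its finite control that every other block involves an entry $\infty$. So again their existence is decidable.

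Let $Y_X$ be the set of vectors of non-negative integers, of the dimension belonging to $X$, that are not less than or equal to any vector of $B_X$. Let $N$ be at least all entries of the finitely many minimal vectors of the sets $Y_X$. Given an $N$-solution, replace each $\infty$ with $n$, so that all blocks still have length at least $n$. Each vector $\beta'$ obtained agrees with some $\beta \in B_X$ wherever $\beta$ is less than $N$. If $\beta'$ were greater than or equal to a minimal vector of $Y_X$, then so would $\beta$ be, which is impossible. Hence, $\beta'$ is less than or equal to a vector of $B_X$, and using these larger vectors gives a solution.
\qed \end{proof}

\section{A Family of Non-Generators}
\label{sec:family}

Let $\Pi = \{0,1,[,]\}$, and let $\pi$ be the homomorphism that erases the two brackets. Given a two-counter machine $Z$, replace every production $A \to \alpha$ of the grammar in Lemma \ref{undecidable} with $A \to [\alpha]$. This gives a parenthesis grammar without expansive nonterminals. Its language $P_Z \subseteq \Pi^*$ satisfies $\pi(P_Z) = C_Z$. With two new letters $\#$ and $e$, define
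\begin{eqnarray*}
L_Z^0 & = & \{u\#e^kwe^k \mid u \in P_Z, \ w \in E, \ k \geq 0\},\\
L^+ & = & \{u\#e^iwe^j \mid u \in \Pi^*, \ \pi(u) \notin \MAX, \ w \in \Delta^+, \ \ex(w) > 0, \ i,j \geq 0\},\\
L^- & = & \{u\#e^iwe^j \mid u \in \Pi^*, \ \pi(u) \notin \MIN, \ w \in \Delta^+, \ \ex(w) < 0, \ i,j \geq 0\},
\end{eqnarray*}
and let $L_Z = L_Z^0 \cup L^+ \cup L^-$. Then $L^+ \cup L^-$ is a one-counter language, and $L_Z$ is context-free.

The language $L_Z^0$ contains a copy of $E$ after every prefix $u \in P_Z$, and the other two languages hide these copies. If $\pi(u) \notin \MAX$, then the left side of any iterating pair of $E$ can be repeated alone, and if $\pi(u) \notin \MIN$, then the right side can. A copy is left exposed only when $u$ describes a halting computation.

\begin{proposition}
\label{nongenerator}
If $Z$ does not halt, then $L_Z \in \Nge$.
\end{proposition}
\begin{proof}
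Suppose that $E = \tau(L_Z)$ for a finite transducer $\tau$, which can be assumed to read at most one letter in each transition. The language $\tau(L^+ \cup L^-)$ is a one-counter language contained in $D$. By Lemmas \ref{richgenerates} and \ref{richexists}, it contains only finitely many of the words $t_h$. Thus, $\tau(L_Z^0)$ contains infinitely many.

Take the $\lambda$-free grammar for $L_Z^0$ made of the grammar for $P_Z$, with start symbol $S_P$, together with
$$S_0 \to S_P\#T, \qquad T \to eTe \mid S, \qquad S \to aSbSc \mid d.$$
Its only expansive nonterminal is $S$. Apply the usual triple construction to obtain a grammar for $\tau(L_Z^0)$, and reduce it. Here, $(s,A,s')$ derives the outputs of the paths of $\tau$ from state $s$ to state $s'$ that read a word derived from $A$. When $A$ is a terminal, these outputs form a regular language, which is generated by a separate right-linear grammar.

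By Lemma \ref{richexists}, this grammar has a rich nonterminal. Since it is expansive, it has the form $(s,S,s')$. Richness gives a derivation $(s,S,s') \Rightarrow^* x(s,S,s')z$ with $\varphi(x) \neq \id$. Then also $\varphi(z) \neq \id$, as it is conjugate to $\varphi(x)^{-1}$. This derivation comes from a derivation $S \Rightarrow^+ \tilde{x}S\tilde{z}$, for which $\ex(\tilde{x}) > 0$ and $\ex(\tilde{z}) < 0$. Moreover, $\tau$ has a cycle at $s$ that reads $\tilde{x}$ and writes $x$, and a cycle at $s'$ that reads $\tilde{z}$ and writes $z$.

Take a complete derivation that uses $(s,S,s')$. It gives an accepting path of $\tau$ on some word $u\#e^kwe^k \in L_Z^0$, which is in state $s$ just before some factor of $w$, and in state $s'$ just after it. As $Z$ does not halt, $\pi(u) \notin \MAX$ or $\pi(u) \notin \MIN$. In the first case, insert the cycle at $s$ into the path, so that the input is in $L^+$. In the second case, insert the cycle at $s'$, so that the input is in $L^-$. The new output is in $\tau(L_Z) = E$. However, it is obtained by inserting $x$ or $z$ into a word of $D$, and so it is not in $D$, a contradiction.
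\qed \end{proof}

\section{Testing Grammars with Store Languages}
\label{sec:tests}

Equality with $L_Z$ will not be tested directly. Instead, enough of its consequences are tested to obtain the following.

\begin{proposition}
\label{procedure}
There is a procedure which, given a two-counter machine $Z$ and a context-free language $K$, either accepts or runs forever, such that
\begin{enumerate}
\item if $K = L_Z$, then it accepts, whichever grammar for $K$ is given,
\item if it accepts and $Z$ halts, then $K$ is a generator.
\end{enumerate}
\end{proposition}

The procedure accepts when all four of the tests below have been passed.

\medskip
\noindent {\bf Test 1.} $K$ is a non-empty subset of $\Pi^*\#e^*\Delta^+e^*$.
\medskip

This is decidable, and it is assumed from now on. For $u \in \Pi^*$, let
$$K[u] = \{w \in \Delta^+ \mid u\#e^iwe^j \in K \mbox{~for some~} i,j\}.$$
Erase the letter $e$ from $K$, and construct a reduced grammar in Greibach normal form for the result. Let $\St(u)$ be the set of words $\gamma$ over the nonterminals such that $u\#\gamma$ has a leftmost derivation. These are the contents of the pushdown of the corresponding $\NPDA$ after it reads $u\#$. Each $\St(u)$ is finite, and
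\begin{equation}
\label{quotient}
K[u] = \bigcup_{\gamma \in \St(u)} L(\gamma).
\end{equation}
The $\NPDA$ can be given a special state that it is in exactly when it has just read $\#$. Therefore, $\St = \bigcup_u \St(u)$ is effectively regular by Proposition \ref{known}(2).

Every nonterminal $X$ occurring in $\St$ has $L(X) \subseteq \Delta^+$. Call $X$ {\em positive} if $\ex$ is unbounded above on $L(X)$, {\em negative} if it is unbounded below, and {\em tame} if it is neither. By Proposition \ref{known}(1), these properties are decidable, and the finite set $\ex(L(X))$ can be computed when $X$ is tame. Let $U^+$ (respectively $U^-$) be the set of all $u$ such that some word of $\St(u)$ contains a positive (respectively negative) nonterminal. These two languages are effectively context-free, as an $\NPDA$ can simulate the derivation of $u\#$ and then pop its pushdown in search of such a symbol.

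\medskip
\noindent {\bf Test 2.} $\pi(U^+) \cap \MAX = \emptyset$ and $\pi(U^-) \cap \MIN = \emptyset$.
\medskip

This is decidable by Proposition \ref{decidable}.

For a tame $X$ and $m \in \ex(L(X))$, let $L(X,m) = \{w \in L(X) \mid \ex(w) = m\}$. This is effectively context-free, because it is enough to check the excess modulo a sufficiently large number. Consider all sequences $(X_1,m_1)\cdots(X_k,m_k)$ of such pairs with $X_1\cdots X_k \in \St$ and $m_1 + \cdots + m_k = 0$. A pair is {\em used} if it occurs in one of them. Since $\St$ is regular, these sequences are accepted by an $\NCM$ that adds up the positive and the negative $m_i$ on two counters. So the used pairs can be computed.

\medskip
\noindent {\bf Test 3.} For every used pair $(X,m)$, $\varphi$ is constant on $L(X,m)$.
\medskip

This is decidable, as noted in Section \ref{sec:prelims}.

Lastly, take a reduced grammar for $K$ itself in Chomsky normal form. For each of its nonterminals $A$, let $Q_A$ be the set of all $u \in \Pi^*$ such that the start symbol derives $u\#e^iAe^j$ for some $i,j$. Let $E_A$ be $L(A)$ with the letter $e$ erased. Both are effectively context-free, and
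\begin{equation}
\label{inside}
E_A \subseteq K[u] \mbox{~for all~} u \in Q_A.
\end{equation}
If $Q_A \neq \emptyset$ and $\ex$ is bounded on $E_A$, then $\{w \in E_A \mid \ex(w) = 0\}$ is effectively context-free as above. When it is non-empty, construct a reduced grammar $G_A$ for it. Call $A$ {\em good} if $Q_A \neq \emptyset$ and one of the following is true:
\begin{itemize}
\item $\ex$ is unbounded on $E_A$,
\item $G_A$ is defined, $L(G_A) \subseteq D$, and $G_A$ has a rich nonterminal.
\end{itemize}

\noindent {\bf Test 4.} There is a set ${\cal A}$ of good nonterminals with $\bigcup_{A \in {\cal A}} Q_A = P_Z$.
\medskip

The good nonterminals can be enumerated, and for each set ${\cal A}$ the equality is decidable by Proposition \ref{known}(4). Thus, if Test 4 holds, then this is eventually discovered.

\begin{table}
\caption{The tests applied to $K$ and $Z$, with the purpose of each in column 2, and the reason it can be carried out in column 3.}
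\begin{center}
\begin{tabular}{l | l | l}
test & what it ensures & carried out using \\ \hline
1 & the words have the correct form & inclusion in a regular language \\
2 & $\ex$ is bounded on $K[u]$ if $\pi(u) \in \MAX \cap \MIN$ & Proposition \ref{decidable} \\
3 & for such $u$, excess zero allows finitely many values of $\varphi$ & Proposition \ref{known}(2),(3) \\
4 & for such $u \in P_Z$, $K[u]$ contains a copy of $E$ & Proposition \ref{known}(4)
\end{tabular}
\end{center}
\label{tests}
\end{table}

Proposition \ref{procedure} follows from the next two lemmas.

\begin{lemma}
\label{passes}
If $K = L_Z$, then all four tests hold.
\end{lemma}
\begin{proof}
Test 1 is clear. If $u \in U^+$, then $K[u]$ contains a word of positive excess by Equation (\ref{quotient}). This can only come from $L^+$, and so $\pi(u) \notin \MAX$. Similarly for $U^-$, and Test 2 holds.

Notice that a word of excess zero in $K[u]$ can only come from $L_Z^0$. So it is in $E$, and $u \in P_Z$. Let $(X_1,m_1)\cdots(X_k,m_k)$ be a sequence as in the definition of used pairs. Then $L(X_1,m_1)\cdots L(X_k,m_k) \subseteq E \subseteq D$, and each of the factors is non-empty. By cancellation, $\varphi$ is constant on each factor. Hence, Test 3 holds.

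For Test 4, let ${\cal A}$ be the set of all $A$ such that $Q_A \neq \emptyset$ and $E_A$ contains $t_h$ for infinitely many $h$. Let $A \in {\cal A}$. By Equation (\ref{inside}) and the remark above, $Q_A \subseteq P_Z$, and all words of excess zero in $E_A$ are in $D$. If $\ex$ is bounded on $E_A$, then $G_A$ has a rich nonterminal by Lemma \ref{richexists}. Thus, $A$ is good.

It remains to show that every $u \in P_Z$ is in $Q_A$ for some $A \in {\cal A}$. Fix $h \geq 1$, and take a derivation tree for $u\#e^kt_he^k$, where $k$ is large. Let $\nu$ be the lowest node whose yield includes all of $t_h$. Suppose that this yield includes $\#$. Then the subtree at the left child of $\nu$ derives all of the first $e^k$, none of the second, and at most $l = |u|+1+|t_h|$ other letters. In this subtree, the paths to these other letters form at most $2l$ segments without branching, and everything that hangs from the segments derives only $e$'s. If $k$ is large enough in terms of $l$ and the grammar, then a label is repeated along one segment, or along a path in one of the hanging subtrees. Repeating the part of the tree between these two nodes shows that $u\#e^{k'}t_he^k \in K$ for some $k' > k$. This word is not in $L_Z$, a contradiction.

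Hence, the yield of $\nu$ is in $e^*t_he^*$, and its label $A$ satisfies $u \in Q_A$ and $t_h \in E_A$. The same label is obtained for infinitely many $h$, and that label is in ${\cal A}$.
\qed \end{proof}

\begin{lemma}
\label{sound}
If all four tests hold and $Z$ halts, then $K$ is a generator.
\end{lemma}
\begin{proof}
By Lemma \ref{undecidable}, there is $u \in P_Z$ with $\pi(u) \in \MAX \cap \MIN$. By Test 2, $u \notin U^+ \cup U^-$, and so the words of the finite set $\St(u)$ contain only tame nonterminals. By Equation (\ref{quotient}), $K[u]$ is a finite union of products $L(X_1,m_1)\cdots L(X_k,m_k)$ with $X_1\cdots X_k \in \St$. The excess is constant on each product. When it is zero, all of the pairs are used, and $\varphi$ is constant on the product by Test 3.

Therefore, $\ex$ takes finitely many values on $K[u]$, and $\varphi$ takes finitely many values on the words of $K[u]$ of excess zero. A finite automaton can pick out the words of $K[u]$ that are in $D$, by computing the excess modulo a large number, and computing the image of $\varphi$ in a finite group where none of these values other than $\id$ becomes trivial. Hence, $K' = K[u] \cap D$ is in $\Trio(K)$.

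By Test 4, $u \in Q_A$ for some good $A$. Then $E_A \subseteq K[u]$ by Equation (\ref{inside}), so $\ex$ is bounded on $E_A$. Thus, $G_A$ has a rich nonterminal, and $L(G_A) \subseteq K' \subseteq D$. By Lemma \ref{richgenerates}, $E \in \Trio(K') \subseteq \Trio(K)$, and $K$ is a generator by Proposition \ref{known}(5).
\qed \end{proof}

\section{Non-Principality of the Non-Generators}
\label{sec:main}

Combining Propositions \ref{nongenerator} and \ref{procedure} gives the main result.

\begin{theorem}
\label{main}
Let ${\cal G}$ be a recursively enumerable set of context-free grammars such that $L(G) \in \Nge$ for all $G \in {\cal G}$. Then there is a language in $\Nge$ that is not generated by any grammar in ${\cal G}$. Moreover, a grammar for such a language can be computed from an algorithm that enumerates ${\cal G}$.
\end{theorem}
\begin{proof}
Let ${\cal Z}$ be the set of two-counter machines $Z$ such that the procedure of Proposition \ref{procedure} accepts $Z$ together with some $G \in {\cal G}$. Then ${\cal Z}$ is recursively enumerable. By the second part of that proposition, no machine in ${\cal Z}$ halts.

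The set of two-counter machines that do not halt is many-one complete for the complements of the recursively enumerable sets \cite{Minsky}, and hence it is productive \cite{Rogers}. That is, from an enumeration of ${\cal Z}$, a machine $Z \notin {\cal Z}$ that does not halt can be computed. By Proposition \ref{nongenerator}, $L_Z \in \Nge$. If $L_Z = L(G)$ for some $G \in {\cal G}$, then $Z \in {\cal Z}$ by the first part of Proposition \ref{procedure}, a contradiction.
\qed \end{proof}

\begin{corollary}
\label{closure}
For every finite set of non-generators, the smallest substitution-closed full AFL containing it is properly contained in $\Nge$. In particular, $\Nge$ is not a principal full trio, and it is not a principal full AFL.
\end{corollary}
\begin{proof}
This full AFL is contained in $\Nge$ by Proposition \ref{known}(6). Finite transductions, union, concatenation, Kleene star, and substitution are all effective on context-free grammars. So grammars for exactly the languages of this full AFL can be enumerated, and Theorem \ref{main} applies.
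\qed \end{proof}

The same proof applies to any finite set of operations that are effective on grammars and preserve $\Nge$. Also, starting from a language that generates the linear languages and one that generates the one-counter languages gives the theorem of Boasson \cite{Boasson1973} as a special case. Lastly, every non-generator can be effectively exceeded.

\begin{corollary}
Given a grammar for a non-generator $L$, a grammar can be constructed for a non-generator $L'$ with $\Trio(L) \subsetneq \Trio(L')$.
\end{corollary}
\begin{proof}
By Theorem \ref{main}, construct $M \in \Nge - \Trio(L)$, and let $L' = \$_1L \cup \$_2M$ for two new letters $\$_1,\$_2$. Then $L' \in \Nge$ by Proposition \ref{known}(6), and both $L$ and $M$ are in $\Trio(L')$.
\qed \end{proof}

\section{Conclusion}

It was shown that the non-generators of the context-free languages do not form a principal family, and more generally that they cannot be described by any recursively enumerable set of grammars. The languages used are non-generators because every prefix in $P_Z$ fails at least one of two conditions. By examining the contents of the pushdown, each condition can be checked separately against an arbitrary grammar, while the statement that one of them always fails is the non-halting problem.

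Several questions are not answered here. The languages $L_Z$ are built with nondeterministic choices, and we do not know whether a single non-generator can generate all of the deterministic non-generators. The proof also depends on the language $E$, and it does not determine whether the largest proper full trios inside the linear languages and inside the one-counter languages are principal.

\begin{thebibliography}{99}

\bibitem{ABBN} J.-M. Autebert, J. Beauquier, L. Boasson, M. Nivat, Quelques probl\`emes ouverts en th\'eorie des langages alg\'ebriques, RAIRO Informatique Th\'eorique 13 (1979) 363--378.

\bibitem{Beauquier} J. Beauquier, G\'en\'erateurs alg\'ebriques et syst\`emes de paires it\'erantes, Theoretical Computer Science 8 (1979) 293--323.

\bibitem{Berstel} J. Berstel, Transductions and Context-Free Languages, Teubner, 1979.

\bibitem{BerstelBoasson} J. Berstel, L. Boasson, Context-free languages, in: Handbook of Theoretical Computer Science, Vol.~B, Elsevier, 1990, pp. 59--102.

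\bibitem{Boasson1973} L. Boasson, The inclusion of the substitution closure of linear and one-counter languages in the largest sub-AFL of the family of algebraic languages is proper, Information Processing Letters 2 (1973) 135--140.

\bibitem{Boasson1985} L. Boasson, Non-g\'en\'erateurs alg\'ebriques et substitution, RAIRO Informatique Th\'eorique 19 (1985) 125--136.

\bibitem{GreibachStore} S. A. Greibach, A note on pushdown store automata and regular systems, Proceedings of the American Mathematical Society 18 (1967) 263--268.

\bibitem{GreibachChains} S. A. Greibach, Chains of full AFL's, Mathematical Systems Theory 4 (1970) 231--242.

\bibitem{HH} J. Hartmanis, L. A. Hemachandra, Complexity classes without machines: on complete languages for UP, Theoretical Computer Science 58 (1988) 129--142.

\bibitem{HU} J. E. Hopcroft, J. D. Ullman, Introduction to Automata Theory, Languages, and Computation, Addison-Wesley, 1979.

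\bibitem{Ibarra1978} O. H. Ibarra, Reversal-bounded multicounter machines and their decision problems, Journal of the ACM 25 (1978) 116--133.

\bibitem{IM} O. H. Ibarra, I. McQuillan, On store languages and applications, Information and Computation 267 (2019) 28--48. arXiv:2010.00523.

\bibitem{Knuth} D. E. Knuth, A characterization of parenthesis languages, Information and Control 11 (1967) 269--289.

\bibitem{LS} R. C. Lyndon, P. E. Schupp, Combinatorial Group Theory, Springer, 1977.

\bibitem{McNaughton} R. McNaughton, Parenthesis grammars, Journal of the ACM 14 (1967) 490--500.

\bibitem{Minsky} M. L. Minsky, Computation: Finite and Infinite Machines, Prentice-Hall, 1967.

\bibitem{MS} D. E. Muller, P. E. Schupp, Groups, the theory of ends, and context-free languages, Journal of Computer and System Sciences 26 (1983) 295--310.

\bibitem{Parikh} R. J. Parikh, On context-free languages, Journal of the ACM 13 (1966) 570--581.

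\bibitem{Rogers} H. Rogers, Jr., Theory of Recursive Functions and Effective Computability, McGraw-Hill, 1967.

\end{thebibliography}

\end{document}
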